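\documentclass{article}
\usepackage[lmargin=3.2cm,rmargin=3.2cm]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumerate}
\usepackage[linesnumbered,algoruled,vlined]{algorithm2e}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}[section]

\begin{document}

\title{On the Enumeration of the Vertices and Extreme Directions of a Polyhedron}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Polyhedral approximation methods repeatedly convert a system of linear inequalities into a list of vertices and extreme directions. It is a long-standing question whether this can be done quickly when the list is short. We give a deterministic algorithm that finds all $N$ vertices and extreme directions of a line-free rational polyhedron with $m$ inequalities in time $\exp(m^{o(1)}\log^6N)$, up to a factor polynomial in the encoding length. Dimension and degeneracy are arbitrary. In order to stop early, the algorithm needs an upper bound on $N$, which then replaces $N$ in the estimate. If the nonzero slacks at each vertex and extreme direction have bounded ratio, as for half-integral polytopes in standard form, it needs no such bound and stops in time $\exp(m^{o(1)}(\log N)^{O(1)})$. Both results rest on a frequency theorem for incomplete lists of extreme rays.
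\end{abstract}

\section{Introduction}

A cutting scheme approximates a convex set by computing the vertices of an enclosing polyhedron and cutting off those that are too far away. D\"orfler \cite{Doe22} extends this approach to unbounded spectrahedra through the notion of $(\varepsilon,\delta)$-approximation, and D\"orfler and L\"ohne \cite{DL23} treat spectrahedral shadows by homogenization. These methods convert inequalities into vertices and directions in every iteration. In \cite{Doe22} this step is singled out as the obstacle to efficiency, with reference to the theorem of Khachiyan, Boros, Borys, Elbassioni and Gurvich \cite{KBBEG08} that generating the vertices of an unbounded polyhedron is NP-hard.

That theorem concerns the vertices alone and does not count the extreme directions as output. An approximation method needs both. Listing both is equivalent to the vertex enumeration problem for polytopes, and by polarity to the convex hull problem. Its complexity in terms of input and output size is a central problem of computational polytope theory, see \cite[Problems 1--3]{KP03} and \cite{JZ04}.

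Polynomial total time is known for simple polytopes \cite{AF92}, simplicial polytopes \cite{BFM98}, network polyhedra \cite{Pro94} and $0/1$-polytopes \cite{BL98}. The standard general methods have superpolynomial examples \cite{ABS97,Bre99}. For $m$ inequalities in dimension $d\geq4$, the general bounds are $O(m^{\lfloor d/2\rfloor})$ for fixed $d$ \cite{Cha93} and the trivial $2^{O(m)}$. Neither improves when the output is small. Approximate enumeration is studied in \cite{Loe20}, and the certification of a computed list in \cite{AIS26}.

We prove an output-sensitive bound that holds for all line-free rational polyhedra. Let $N\geq2$ be an upper bound on the number of vertices and extreme directions, and let $L$ be the encoding length of the input. Theorem \ref{TMAIN} states that, given $N$, all of them can be computed in time
\begin{equation}\label{EBOUND}
L^{O(1)}\exp\bigl(\varphi(m)\log^6N\bigr),\qquad \varphi(m)=2^{O((\log m)^{2/3})}=m^{o(1)}.
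\end{equation}
If $N$ is polynomial or quasi-polynomial in $m$, this is $L^{O(1)}2^{m^{o(1)}}$. We are not aware of an earlier bound of this form. If no bound is given, the last vertex or direction is still printed within time \eqref{EBOUND}, with $N$ the true number, but the algorithm may not know that it has finished. We remove this limitation for polyhedra with bounded slack ratios (Theorem \ref{TSPREAD}). We do not remove it in general.

The design follows the dualization algorithm of Fredman and Khachiyan \cite{FK96}, in which a frequent variable makes one branch of a recursion much smaller than the other. Our main work is a substitute for their frequency lemma that holds for polyhedral cones. Its proof plays the number of rays against the number of facets through concentration, an idea that goes back to Figiel, Lindenstrauss and Milman \cite{FLM77}. We also use reweighting in the manner of Littlestone \cite{Lit88} and Clarkson \cite{Cla95}, and the sunflower argument of Erd\H{o}s and Rado \cite{ER60}.

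Section \ref{S2} fixes notation. Section \ref{S3} introduces two operations on incomplete lists of rays. The frequency theorem is proved in Section \ref{S4}, and Section \ref{S5} contains the algorithm and its consequences.

\section{Preliminaries}\label{S2}

We write $[n]=\{1,\dots,n\}$ and $\log$ for the binary logarithm. The support of a vector $p$ is $\supp p$, and $\cone V$ is the conical hull of $V$, with $\cone\emptyset=\{0\}$. All cones considered are of the form
\begin{equation}\label{ECONE}
C=E\cap\R^J_+,
\end{equation}
where $J$ is a finite set of \emph{coordinates} and $E\subseteq\R^J$ is a linear subspace.

This covers every nonempty line-free polyhedron $P=\{x\in\R^d\mid Ax\leq b\}$. Take for $E$ the image of the injective map $(t,x)\mapsto(t,tb-Ax)$. The extreme rays of $C$ with $t>0$ correspond to the vertices of $P$, and those with $t=0$ to its extreme directions. Equations in the description of $P$ only make $E$ smaller. We call $C$ the \emph{slack cone} of $P$.

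We use two standard facts, see \cite{Sch86}. First, if $f$ generates an extreme ray of $C$ and $p\in C$ has $\supp p\subseteq\supp f$, then $p$ is a multiple of $f$. In particular, there are at most $2^{|J|}$ extreme rays. Second, by Farkas' lemma, a linear form that is nonnegative on $C$ agrees on $E$ with a nonnegative combination of coordinates.

A ray generated by $f\geq0$ has \emph{spread at most $\kappa$} if any two nonzero entries of $f$ differ by a factor of at most $\kappa$.

Finally, let $T$ be a sum of $R$ independent random variables with values in $[0,w]$, let $\mathbb{E}T\leq\mu$, and let $t>0$. The Hoeffding and Chernoff bounds \cite{Hoe63} give
\begin{equation}\label{ECH}
\Pr\bigl[|T-\mathbb{E}T|\geq tR\bigr]\leq2\exp(-2Rt^2/w^2),\qquad
\Pr[T\geq t]\leq(e\mu/t)^{t/w}.
\end{equation}

\section{Incomplete $V$-Representations}\label{S3}

\begin{definition}
A \emph{pair} $(C,V)$ consists of a cone \eqref{ECONE} and a finite list $V$ of nonzero vectors of $C$, with repetitions allowed. An extreme ray of $C$ is \emph{missing} if it contains no member of $V$. The pair is \emph{complete} if no ray is missing, that is, if $C=\cone V$. A coordinate is \emph{settled} if it is positive on the generators of all missing rays, and \emph{unsettled} otherwise.
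\end{definition}

If $h$ is settled, the face $\{p\in C\mid p_h=0\}$ has no missing ray and is therefore contained in $\cone V$.

\begin{definition}
The \emph{restriction} of $(C,V)$ at a coordinate $h$ keeps those vectors of $C$ and members of $V$ that vanish at $h$. The \emph{contraction} of $(C,V)$ by $z\in C$ deletes the coordinates in $\supp z$ from all vectors and discards the members of $V$ that become zero.
\end{definition}

Restriction passes to a face. Contraction generalizes the passage to a vertex figure.

\begin{lemma}\label{LMINOR}
Restrictions and contractions of pairs are pairs, and the following hold.
\begin{enumerate}[(i)]
\item The restriction at $h$ is incomplete if and only if $h$ is unsettled.
\item Every missing ray of a restriction or contraction is the image of a missing ray of $(C,V)$. Hence the number of missing rays and their maximal spread do not increase, and a settled coordinate stays settled unless it is deleted.
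\item Suppose that a sequence of these operations restricts at the coordinates in $B$ and deletes those in $D$. Let $\pi$ be the map that deletes $D$. The resulting cone is $\pi\{p\in C\mid p_B=0\}$. The resulting list consists of the $\pi(v)$ with $v\in V$, $v_B=0$ and $\supp v\not\subseteq D$.
\end{enumerate}
\end{lemma}

\begin{proof}
A restriction has the form \eqref{ECONE}, and its extreme rays are the extreme rays of $C$ that vanish at $h$. This gives (i), and (ii) for restrictions.

Let $\pi$ delete $\supp z$. If $p\in E$ and $\pi(p)\geq0$, then $p+tz\in C$ for large $t$. So $\pi(C)$ is the set of nonnegative vectors in $\pi(E)$ and has the form \eqref{ECONE}. It is generated by the images of the extreme rays of $C$. Each of its extreme rays is therefore such an image, and it can be missing only if the original ray is. This proves (ii). Statement (iii) follows by induction on the number of operations.
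\end{proof}

\begin{lemma}\label{LSHIFT}
Let $h$ be settled and let $z\in V$ satisfy $z_h=0$. If the contraction by $z$ is complete, then for every $f\in C$ we have $f+tz\in\cone V$ for all large $t$.
\end{lemma}

\begin{proof}
By completeness, $f=u+g$ with $u\in\cone V$, $g\in E$ and $\supp g\subseteq\supp z$. For large $t$ the vector $g+tz$ lies in $C$. It vanishes at $h$, so it lies in $\cone V$.
\end{proof}

\section{A Frequency Theorem for Incomplete Pairs}\label{S4}

Throughout this section $m,N\geq2$ are integers and $(C,V)$ is an incomplete pair with $|J|\leq m$ and $|V|\leq N$. We put
\begin{gather*}
s=\lceil(\log m)^{1/3}\rceil+1,\qquad \ell=\lceil\log N\rceil+1,\qquad n=4s^2,\qquad \delta=\tfrac1{32},\\
\varepsilon=\frac{2^{-s^2}}{n},\qquad \theta=\frac{2^{-s^2}}{6\ell},\qquad \lambda=\delta^{n+1},\qquad R=2\ell\Bigl(\frac{2^n}{\theta\lambda}\Bigr)^2 .
\end{gather*}
Thus $s\geq2$, $m\leq2^{s^3}$, and $R=2^{O(s^2)}\ell^3$ is an integer. We assume one of two hypotheses, each of which comes with a value of one more parameter $k$.
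\begin{itemize}
\item[(A)] At most $N$ rays are missing, and $k=2R(32\ell)^2$.
\item[(B)] Every missing ray has spread at most $\kappa$, where $\kappa\geq2$ is an integer, and $k=(2\kappa R)^{\lceil128\ln\kappa\rceil}$.
\end{itemize}
By Lemma \ref{LMINOR}, both are inherited by restrictions and contractions.

\begin{definition}
A \emph{sparse system} is a list $h_1,\dots,h_k$ of settled coordinates, with repetitions allowed, such that each $v\in V$ has $v_{h_i}>0$ for at most $\ell$ indices $i$.
\end{definition}

We first find a missing ray that nearly minimizes many different combinations of settled coordinates at once. This is the only place where (A) or (B) is used.

\begin{lemma}\label{LCORNER}
Let $h_1,\dots,h_k$ be settled, and let $M$ consist of one generator of each missing ray. There are $f\in M$, pairwise disjoint sets $I_0,\dots,I_R\subseteq[k]$ and linear forms $\xi_r(p)=\sum_{i\in I_r}\beta_ip_{h_i}$ with $\beta_i\geq0$, such that for all $r\in[R]$ and $g\in M$
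\begin{equation}\label{ECORNER}
\xi_0(f)\leq\delta,\qquad(\xi_0+\xi_r)(f)\leq1+\delta,\qquad(\xi_0+\xi_r)(g)\geq1 .
\end{equation}
\end{lemma}

\begin{proof}
Assume (A) and put $\tau=32\ell$. Assign to each $\tau$-element set $I\subseteq[k]$ some $g\in M$ that minimizes $\prod_{i\in I}g_{h_i}$. Some $f\in M$ is assigned to a family $\mathcal I$ that contains at least a fraction $1/N$ of these sets. For $|K|\leq\tau$, let $d(K)$ be the fraction of the $\tau$-element supersets of $K$ that belong to $\mathcal I$. Choose $K$ inclusion-maximal with $d(K)\geq2^{|K|}/N$. Then $|K|\leq\log N<\ell$.

Take a maximal collection of pairwise disjoint sets $I\setminus K$ with $K\subseteq I\in\mathcal I$. Suppose it has fewer than $R$ members. Its union meets every such $I$, so some $i\notin K$ lies in at least a fraction $1/(R\tau)$ of them. Then
\[
d(K\cup\{i\})\geq\frac{d(K)}{R\tau}\cdot\frac{k-|K|}{\tau-|K|}\geq\frac{k}{R\tau^2}\,d(K)=2d(K),
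\]
which contradicts the choice of $K$. So the collection contains sets $I_1,\dots,I_R$. Put $I_0=K$ and $\beta_i=1/(\tau f_{h_i})$. Then $\xi_0(f)=|K|/\tau\leq\delta$ and $(\xi_0+\xi_r)(f)=1$. Since $K\cup I_r\in\mathcal I$, the inequality of arithmetic and geometric means gives $(\xi_0+\xi_r)(g)\geq1$.

Now assume (B). Let $\psi(I)=\min_{g\in M}\sum_{i\in I}g_{h_i}$, and let $c>0$ be the least of all the numbers $g_{h_i}$. Using a generator that attains $c$, we get $c|I|\leq\psi(I)\leq\kappa c|I|$. Split $[k]$ recursively into $2\kappa R$ equal parts, down to singletons. The depth of this tree is $\lceil128\ln\kappa\rceil$, and $(1+\delta/2)^{\lceil128\ln\kappa\rceil}\geq\kappa$. Hence some node $I$ with parts $I_r$ satisfies
\[
\psi(I)\leq(1+\delta/2)\sum_r\psi(I_r),
\]
for otherwise $\psi([k])>\kappa ck$.

Let $f$ attain $\psi(I)$. Put $I_0=\emptyset$ and $\xi_r(p)=\sum_{i\in I_r}p_{h_i}/\psi(I_r)$. Then $\xi_r\geq1$ on $M$, and the mean of the numbers $\xi_r(f)-1\geq0$, weighted by $\psi(I_r)$, is at most $\delta/2$. So the parts with $\xi_r(f)\leq1+\delta$ carry at least half of the weight. Each part carries at most a fraction $1/(2R)$ of it. Thus there are at least $R$ such parts, and we keep $R$ of them.
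\end{proof}

\begin{theorem}\label{TFREQ}
Let $h_1,\dots,h_k$ be a sparse system. Let $Z$ be a nonempty sublist of $V$ such that every $z\in Z$ vanishes at $h_1,\dots,h_k$ and the contraction by $z$ is complete. Then some unsettled coordinate is positive on at least $\varepsilon|Z|$ members of $Z$.
\end{theorem}

The idea is as follows. Take a missing ray and an inequality that separates it from $V$. Each $z\in Z$ yields a decomposition of the ray, shifted by $z$, into members of $V$. Each $\xi_r$ yields a decomposition of the shifted inequality into coordinates. If no unsettled coordinate were frequent, random recombination of these pieces would give a point of $C$ that violates an inequality valid for $C$.

\begin{proof}
Suppose that every unsettled coordinate is positive on fewer than $\varepsilon|Z|$ members of $Z$.

\smallskip\noindent\emph{Step 1: sampling.}
Draw $z_1,\dots,z_n$ from $Z$ independently and uniformly. The \emph{type} of a coordinate $h$ is the set $\{j\in[n]\mid(z_j)_h>0\}$. The type of a given unsettled coordinate has more than $s$ elements with probability at most $(n\varepsilon)^{s+1}<2^{-s^3}\leq1/m$. We can thus fix $z_1,\dots,z_n$ so that all unsettled coordinates have types of size at most $s$.

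\smallskip\noindent\emph{Step 2: normalization.}
Let $Q=\cone V$, and let $Q^*$ be the cone of linear forms that are nonnegative on $V$. For $q\in Q^*$ put
\[
\gamma(q)=\bigl(q(z_1)\cdots q(z_n)\bigr)^{1/n}.
\]
Let $g$ generate a missing ray. Then $g\notin Q$, so $q(g)<0$ for some $q\in Q^*$. By Lemma \ref{LSHIFT} there is $t>0$ with $g+tz_j\in Q$ for all $j$, whence $-q(g)\leq t\gamma(q)$ for all $q\in Q^*$. The supremum of $-q(g)/\gamma(q)$ over all $q\in Q^*$ with $q(g)<0$ is therefore positive and finite. Scale $g$ so that it equals $1$, and let $M$ be the set of generators scaled in this way. Then
\begin{equation}\label{ENORM}
q(g)+\gamma(q)\geq0\qquad\text{for all }q\in Q^*,\ g\in M.
\end{equation}

Take $f$ and $\xi_0,\dots,\xi_R$ from Lemma \ref{LCORNER}. These forms are nonnegative on $C$ and vanish on every $z_j$. By sparsity, for each $v\in V$ the set $O(v)=\{r\in[R]\mid\xi_r(v)>0\}$ has at most $\ell$ elements. Since $C=\cone(V\cup M)$, \eqref{ECORNER} and \eqref{ENORM} give
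\begin{equation}\label{EVALID}
q+\gamma(q)(\xi_0+\xi_r)\geq0\quad\text{on }C,\qquad\text{for all }q\in Q^*,\ r\in[R].
\end{equation}
Choose $y\in Q^*$ with $\gamma(y)=1$ and $y(f)\leq\delta-1$. Replacing each $z_j$ by $z_j/y(z_j)$ does not change $\gamma$. We may thus assume $y(z_j)=1$ for all $j$.

\smallskip\noindent\emph{Step 3: decompositions.}
For $j\in[n]$ let
\[
u_j=f+\delta\bar z+\delta^{-n}z_j,\qquad\text{where }\bar z=\frac1n\sum_{i=1}^nz_i .
\]
Every $q\in Q^*$ satisfies
\[
q(u_j)-q(f)\geq\frac1n\Bigl(\delta^{1-n}q(z_j)+\sum_{i\neq j}\delta\,q(z_i)\Bigr)\geq\gamma(q).
\]
By \eqref{ENORM} we get $q(u_j)\geq0$, so $u_j\in Q$. Fix representations $u_j=\sum_{v\in V}w_{j,v}v$ with $w_{j,v}\geq0$. We note that
\begin{equation}\label{EU}
y(u_j)\leq\delta^{-n},\qquad\xi_0(u_j)\leq\delta,\qquad(\xi_0+\xi_1)(u_j)\leq2 .
\end{equation}

For $r\in[R]$ let
\[
c_r=\max_{g\in M}\frac{-y(g)}{(\xi_0+\xi_r)(g)}\in(0,1],\qquad a_r=y+c_r(\xi_0+\xi_r).
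\]
Then
\begin{equation}\label{EA}
y\leq a_r\leq y+\xi_0+\xi_r\ \text{ on }C,\qquad a_r(f)\leq2\delta,\qquad a_r(z_j)=1 .
\end{equation}
The form $a_r$ is nonnegative on $V\cup M$, hence on $C$. So it agrees on $E$ with a nonnegative combination of coordinates. It vanishes on some $g\in M$, so only unsettled coordinates occur in this combination. Grouping them by type, we obtain
\[
a_r=\sum_{\sigma\subseteq[n]}a_{r,\sigma}\quad\text{on }E.
\]
Here $a_{r,\sigma}\geq0$ on $C$, $a_{r,\sigma}=0$ if $|\sigma|>s$, and $a_{r,\sigma}(z_j)=0$ if $j\notin\sigma$.

\smallskip\noindent\emph{Step 4: random recombination.}
Independently for each $r\in[R]$, declare $r$ \emph{active} with probability $\theta$ and draw a uniformly random set $\sigma_r\subseteq[n]$. Put $a'_r=(2^n/\theta)\,a_{r,\sigma_r}$ if $r$ is active, and $a'_r=0$ otherwise. Then $\mathbb{E}a'_r=a_r$ on $E$. Define
\[
F=\frac1R\sum_{r=1}^Ra'_r,\qquad F_j=\frac1R\sum_{r:\,j\notin\sigma_r}a'_r .
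\]
For $v\in V$ let $W_r(v)=a'_r(v)/a_r(v)$, with $W_r(v)=1$ if $a_r(v)=0$. In both cases $a'_r(v)=W_r(v)a_r(v)$.

Call $v\in V$ \emph{$j$-marked} if there is an active $r\in O(v)$ with $j\in\sigma_r$ and $|\sigma_r|\leq s$. Let $u'_j$ be the sum of the terms $w_{j,v}v$ for which $v$ is not $j$-marked, and put
\[
p=\frac1n\sum_{j=1}^nu'_j-\frac12f .
\]
We claim that the following hold simultaneously with positive probability:
\begin{enumerate}[(a)]
\item $\bigl|\frac1R\sum_rW_r(v)-1\bigr|\leq\lambda$ for all $v\in V$;
\item $\frac1n\sum_jF_j(u_j)\leq6\delta$;
\item $p\in C$.
\end{enumerate}

For fixed $v$, the variables $W_r(v)$ are independent, have mean $1$ and lie in $[0,2^n/\theta]$. By \eqref{ECH}, (a) fails with probability at most $2Ne^{-4\ell}<1/8$.

Since $a_{r,\sigma}(z_j)=0$ for $j\notin\sigma$, \eqref{EA} gives
\[
\mathbb{E}F_j(u_j)=\frac1R\sum_r\sum_{\sigma\not\ni j}a_{r,\sigma}(f+\delta\bar z)\leq\frac1R\sum_ra_r(f+\delta\bar z)\leq3\delta .
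\]
By Markov's inequality, (b) fails with probability at most $1/2$.

For (c), note that $p\in E$ and that $p_h\geq0$ whenever $f_h=0$. Fix $h$ with $f_h>0$. Then $(u_j)_h\geq f_h>0$. The numbers
\[
\rho_{j,r}=\frac1{(u_j)_h}\sum_{v:\,r\in O(v)}w_{j,v}v_h
\]
lie in $[0,1]$ and satisfy $\sum_r\rho_{j,r}\leq\ell$. Put $T_r=\sum_{j\in\sigma_r}\rho_{j,r}$ if $r$ is active and $|\sigma_r|\leq s$, and $T_r=0$ otherwise. By the definition of marking,
\[
\sum_{j=1}^n\Bigl(1-\frac{(u'_j)_h}{(u_j)_h}\Bigr)\leq\sum_{r=1}^RT_r .
\]
If the right-hand side is at most $n/2$, then $\sum_j(u'_j)_h\geq nf_h/2$, that is, $p_h\geq0$. The $T_r$ are independent, lie in $[0,s]$ and have total mean at most $\theta n\ell$. Hence \eqref{ECH} yields
\[
\Pr[p_h<0]\leq(2e\theta\ell)^{n/(2s)}\leq2^{-2s^3}.
\]
So (c) fails with probability at most $m2^{-2s^3}<1/8$. This proves the claim. Fix an outcome that satisfies (a)--(c).

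\smallskip\noindent\emph{Step 5: the contradiction.}
Let $q=F-(1-\lambda)y$. By (a) and \eqref{EA}, we have $q\in Q^*$ and $q(z_j)\leq2\lambda$ for all $j$. By \eqref{EVALID}, the form
\[
\tilde q=q+2\lambda(\xi_0+\xi_1)
\]
is nonnegative on $C$. Moreover, $\tilde q(f)\geq-(1-\lambda)y(f)\geq1-2\delta$.

Suppose that $v$ is not $j$-marked. If $r\notin O(v)$, then $a'_r(v)\leq W_r(v)(y+\xi_0)(v)$. If $r\in O(v)$ and $a'_r\neq0$, then $r$ is active and $|\sigma_r|\leq s$, so $j\notin\sigma_r$. With (a) this gives $F(v)\leq(1+\lambda)(y+\xi_0)(v)+F_j(v)$, and hence
\[
\tilde q(v)\leq2\lambda y(v)+2\xi_0(v)+2\lambda(\xi_0+\xi_1)(v)+F_j(v).
\]
The right-hand side is nonnegative for all $v\in V$, marked or not. Summing with the weights $w_{j,v}$ and using \eqref{EU}, we get
\[
\tilde q(u'_j)\leq2\lambda\delta^{-n}+2\delta+4\lambda+F_j(u_j)\leq5\delta+F_j(u_j).
\]
By (b),
\[
\tilde q(p)\leq11\delta-\tfrac12(1-2\delta)=-\tfrac18 .
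\]
This contradicts (c).
\end{proof}

The theorem lets us eliminate all members of $V$ that vanish on a sparse system, after only a few restrictions.

\begin{corollary}\label{CELIM}
Let $h_1,\dots,h_k$ be a sparse system, and let $Y$ be the list of all members of $V$ that vanish at $h_1,\dots,h_k$. There is a set $B$ of at most $k$ coordinates with the following property. Restricting at all coordinates in $B$, and then contracting by the sum of the remaining members of $Y$, gives an incomplete pair.
\end{corollary}

\begin{proof}
Repeat the following while members of $Y$ remain in the list. If the contraction by one of them is incomplete, perform it. Otherwise apply Theorem \ref{TFREQ} to the list $Z$ of all remaining members of $Y$, and restrict at the coordinate it provides. No $h_i$ is ever deleted. By Lemma \ref{LMINOR}, the pair stays incomplete and $h_1,\dots,h_k$ stays a sparse system.

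Every step removes a member of $Y$, and every restriction removes at least a fraction $\varepsilon$ of those that remain. Since $|Y|<e^\ell$, there are at most $\ell/\varepsilon\leq k$ restrictions.

Let $B$ and $D$ be the sets of restricted and deleted coordinates at the end. The set $D$ is the union of the supports of the members of $Y$ that were contracted. Such a member vanishes at the coordinates restricted earlier, because it survived. It vanishes at those restricted later, because they had not been deleted. Conversely, every member of $Y$ that vanishes on $B$ has its support in $D$, because none remains. So $D$ is the support of the sum of all members of $Y$ that vanish on $B$. The claim follows from Lemma \ref{LMINOR}(iii).
\end{proof}

\section{An Algorithm for the Enumeration of Vertices and Extreme Directions}\label{S5}

The algorithm looks for restrictions and contractions that empty the list $V$ but leave the cone nonzero. One linear program then gives a missing ray.

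The search works in rounds, each of which halves $|V|$. A round proposes coordinates by a fixed rule. Restricting at an unsettled coordinate preserves incompleteness, while a settled coordinate is added to a growing sparse system. The algorithm cannot tell the two cases apart and tries both. This is affordable because the second case occurs at most $k$ times per round. Once the system is full, Corollary \ref{CELIM} finishes the round.

In Algorithm \ref{ALG}, a coordinate is \emph{free} if it has been neither restricted nor deleted. Given a list $H=(h_1,\dots,h_i)$, the weight of $v$ is $\omega(v)=2^{|\{j\in[i]\mid v_{h_j}>0\}|}$, and the weight of a list is the sum of the weights of its members. The instruction \textbf{branch} means that all alternatives are explored by backtracking. One sequence of choices is called a \emph{run}.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwData{a rational pair $(C_0,V_0)$ and an integer $k\geq1$}
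\KwResult{a generator of a missing ray, or \emph{failure} if no run returns one}
$(C,V)\leftarrow(C_0,V_0)$\;
\While{$V$ is not empty}{
  $\nu\leftarrow|V|$, $H\leftarrow$ empty list\;
  \While{$|V|>\nu/2$ and $|H|<k$}{
    \eIf{some free $h$ has $\omega(\{v\in V\mid v_h>0\})\leq\omega(V)/(4k)$}{
      take the first such $h$ and \textbf{branch}: restrict at $h$, or append $h$ to $H$\label{LLIGHT}\;
    }{
      \textbf{branch} over all free $h$ and restrict at $h$\label{LHEAVY}\;
    }
  }
  \If{$|V|>\nu/2$}{
    \textbf{branch} over all sets of at most $k$ coordinates and restrict at them\label{LSET}\;
    contract by the sum of all members of $V$ that vanish on $H$\label{LCONTR}\;
  }
}
let $B$ and $D$ be the sets of restricted and deleted coordinates\;
maximize $\sum_{h\notin D}p_h$ over $\{p\in C_0\mid p_B=0,\ \sum_hp_h=1\}$\label{LLP}\;
\lIf{the maximum exists and is positive}{\Return an optimal vertex}
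\caption{Search for a missing ray}\label{ALG}
\end{algorithm}

The cone $C$ need not be stored. By Lemma \ref{LMINOR}(iii), everything before line \ref{LLP} depends only on $B$, $D$ and the supports of the members of $V_0$.

\begin{proposition}\label{PALG}
Let $(C_0,V_0)$ have at most $m$ coordinates, and let $|V_0|\leq N$. Algorithm \ref{ALG} has at most $(m+k+1)^{6k\ell}$ runs, and every vector it returns generates a missing ray. If the pair is incomplete and (A) or (B) holds, then it returns a vector.
\end{proposition}

\begin{proof}
Consider a round of any run, that is, one pass through the outer loop. Initially $\omega(V)=\nu$. Appending a coordinate multiplies $\omega(V)$ by at most $1+1/(4k)$, and restrictions do not increase it. Hence
\begin{equation}\label{EWEIGHT}
\omega(V)\leq e^{1/4}\nu\leq2^\ell
\end{equation}
throughout the round. Line \ref{LHEAVY} multiplies $\omega(V)$ by less than $1-1/(4k)$. After $4k$ executions of that line, $|V|\leq\omega(V)\leq e^{-3/4}\nu<\nu/2$. So it is executed at most $4k$ times.

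Each appended coordinate is positive on at most $e^{1/4}\nu/(4k)$ members of $V$. Thus fewer than $\nu/2$ members are positive somewhere on $H$, and line \ref{LCONTR} removes all others. Every round therefore halves $|V|$, and there are at most $\ell$ rounds.

The inner loop has at most $m+k$ iterations. A round is determined by the at most $k$ iterations in which a coordinate is appended, the at most $4k$ choices in line \ref{LHEAVY}, and the at most $k$ coordinates in line \ref{LSET}. This gives the bound on the number of runs.

A returned vector generates an extreme ray of a face of $C_0$, hence of $C_0$. It vanishes on $B$, and its support is not contained in $D$. Since $V$ is empty at the end, no member of $V_0$ has these two properties. So the ray is missing.

Finally, suppose that the pair is incomplete and that (A) or (B) holds. We describe a run in which the pair stays incomplete.
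\begin{itemize}
\item In line \ref{LLIGHT}, restrict if $h$ is unsettled and append otherwise. The entries of $H$ are then settled, and they remain so.
\item In line \ref{LHEAVY}, take a generator $f$ of a missing ray and any $v\in V$. Since $v$ is not a multiple of $f$, there is a coordinate $h$ with $v_h>0=f_h$. It is free and unsettled. Choose it.
\item If line \ref{LSET} is reached, then $|H|=k$, and $H$ is a sparse system by \eqref{EWEIGHT}. Choose the set from Corollary \ref{CELIM}.
\end{itemize}
The final cone of this run is nonzero. By Lemma \ref{LMINOR}(iii), the maximum in line \ref{LLP} is positive.
\end{proof}

We now state the main results. In both, $C=E\cap\R^m_+$ with $m\geq2$ is given by a rational description of $E$ of encoding length $L\geq m$, and $\varphi(m)=2^{c(\log m)^{2/3}}$ for a suitable absolute constant $c$. In particular, $C$ may be the slack cone of a line-free polyhedron with $m-1$ inequalities. The output is then a $V$-representation of that polyhedron.

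\begin{theorem}\label{TMAIN}
There are deterministic algorithms with the following properties.
\begin{enumerate}[(i)]
\item Given $C$ and an upper bound $N\geq2$ on the number of its extreme rays, the first algorithm outputs all extreme rays and stops within time $L^{O(1)}\exp(\varphi(m)\log^6N)$.
\item Given only $C$, the second algorithm prints every extreme ray exactly once. The last one is printed within time $L^{O(1)}\exp(\varphi(m)\log^6N)$, where $N$ is the maximum of $2$ and the number of extreme rays.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) We may assume $N\leq2^m$. Start with an empty list. Call Algorithm \ref{ALG} with the value of $k$ from (A) and append the result to the list. Stop when a call fails or the list has $N$ members. By Proposition \ref{PALG}, the list is then complete.

The members of the list are vertices of $\{p\in C\mid\sum_hp_h=1\}$, so they have encoding length $L^{O(1)}$. Each run thus takes time polynomial in $L$, $N$ and $k$. We have $k=2^{O(s^2)}\ell^5$ and $\ell\leq m+1$, so $\log(m+k+1)=O(s^3)$. The logarithm of the number of runs per call is therefore $2^{O(s^2)}\ell^6$. There are at most $N$ calls, and the time bound follows.

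(ii) Run the first algorithm with the values $2,4,8,\dots,2^m$ in place of $N$, and print each ray when it first appears. Its time bound and the validity of the rays it outputs do not depend on the value being a correct upper bound. The first correct value is less than $2N$.
\end{proof}

\begin{theorem}\label{TSPREAD}
There is a deterministic algorithm that, given $C$ and an integer $\kappa\geq2$ such that all extreme rays of $C$ have spread at most $\kappa$, outputs all extreme rays and stops within time
\[
L^{O(1)}\exp\Bigl(\bigl(\kappa\,\varphi(m)\log N\bigr)^{O(\log\kappa)}\Bigr).
\]
Here $N$ is the maximum of $2$ and the number of extreme rays, and it need not be known. For fixed $\kappa$ the bound is $L^{O(1)}\exp(m^{o(1)}(\log N)^{O(1)})$.
\end{theorem}

\begin{proof}
Extend the list $V$ by calls to Algorithm \ref{ALG} until one fails. In each call use the value of $k$ from (B), computed with $\max\{2,|V|\}$ in place of $N$. Hypothesis (B) does not limit the number of missing rays, so by Proposition \ref{PALG} a failure proves that $V$ is complete. There are at most $N+1$ calls. Each has $\exp(k^{O(1)})$ runs, and $k=(\kappa\,\varphi(m)\log N)^{O(\log\kappa)}$.
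\end{proof}

\begin{example}
Let $P=\{x\in\R^d_+\mid Ax=b\}$ be a polytope whose vertices lie in $\{0,\frac1\kappa,\frac2\kappa,\dots,1\}^d$. The extreme rays of its slack cone are generated by the vectors $(1,x)$, where $x$ is a vertex. They have spread at most $\kappa$, so Theorem \ref{TSPREAD} applies. The case $\kappa=2$ is that of half-integral polytopes in standard form, the first case beyond the $0/1$-polytopes of \cite{BL98}.
\end{example}

The Exponential Time Hypothesis \cite{IP01} asserts that there is $c_0>0$ such that 3-SAT on $t$ variables cannot be solved in time $O(2^{c_0t})$. Under this hypothesis, the hardness theorem of \cite{KBBEG08} has no counterpart in our two settings.

\begin{corollary}
Consider the problem of deciding whether a rational pair $(C,V)$ of total encoding length $L$ is incomplete. Restrict it to a class of instances in which either $C$ has at most $2^{(\log L)^{O(1)}}$ extreme rays, or all extreme rays have spread $O(1)$. Then the problem can be solved in time $2^{L^{o(1)}}$. In particular, it is not NP-hard unless the Exponential Time Hypothesis fails.
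\end{corollary}

\begin{proof}
By Proposition \ref{PALG}, one call to Algorithm \ref{ALG} decides the problem, and $k\ell=L^{o(1)}$ in both cases. A polynomial-time reduction from 3-SAT would then solve instances on $t$ variables in time $2^{t^{o(1)}}$.
\end{proof}

\begin{remark}
Theorem \ref{TMAIN} also applies to facet enumeration. Let a full-dimensional polyhedron be generated by $m$ points and directions. The slack vectors of its valid inequalities on these generators form a cone \eqref{ECONE}. The extreme rays of this cone correspond to the facets, and possibly to the trivial inequality. So the theorem covers both conversions used by the approximation algorithms in \cite{Doe22}. Their termination tests need complete lists, so for this purpose the bound $N$ has to be supplied.
\end{remark}

\section{Conclusion}

All vertices and extreme directions of a line-free rational polyhedron can be found in time $\exp(m^{o(1)}\log^6N)$, up to a polynomial factor, regardless of dimension and degeneracy. Two questions are left open here. The first is whether one can also recognize, in comparable time and for arbitrary polyhedra, that the list is complete. Our proof uses the bound on the number or spread of the missing rays only in Lemma \ref{LCORNER}, so a suitable replacement for that lemma would answer it. The second is whether Theorem \ref{TFREQ} holds with $k$ and $1/\varepsilon$ polynomial in $\log(mN)$. In that case the same algorithm would run in quasi-polynomial time.

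\end{document}
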